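\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\bI}{\mathbf I}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Nonlinear potential theory with cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove pointwise gradient estimates for the $p$-Laplace system $-\Delta_pu=f$, $1<p<\infty$, in terms of a potential that detects cancellation in $f$ and remains finite for distributions that are not measures. On the whole space they read $|Du|^{p-1}\le c\,I_{1-\beta}|I_\beta f|$ for all small $\beta>0$. As a consequence, if $f$ is a divergence-free measure, or satisfies any cocanceling constraint, then $|Du|^{p-1}$ belongs to the Lorentz space $L^{n/(n-1),1}$. This answers a question of Chen, Manfredi and Spector on the whole space and in the interior. The proof rests on a Weyl lemma for very weak $p$-harmonic maps.
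\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
This paper establishes gradient potential estimates for the $p$-Laplace system that are sensitive to cancellation in the data. We consider maps $u:\Omega\to\R^N$ solving
\begin{equation}\label{eq}
-\Delta_pu:=-\dv A(Du)=f\quad\text{in }\Omega\subset\R^n,\qquad A(\xi):=|\xi|^{p-2}\xi,
\end{equation}
where $\Omega$ is open, $n\ge2$, $N\ge1$ and $1<p<\infty$. The datum $f$ is a distribution. We write $I_\gamma=(-\Delta)^{-\gamma/2}$ for the Riesz potential of order $\gamma$.

\subsubsection{Potential estimates for measure data}
If $p=2$ and $f=\mu$ is a measure, then the solution in $\R^n$ that decays at infinity satisfies
\begin{equation}\label{classical}
|Du|^{p-1}\le c\,I_1|\mu|.
\end{equation}
Pointwise estimates of this kind survive in the nonlinear setting. This was shown for the solution itself by Kilpel\"ainen and Mal\'y \cite{KM}, and for its gradient by Mingione \cite{Mi} and by Duzaar and Mingione \cite{DM}. Kuusi and Mingione obtained \eqref{classical} for $p>2$, first for equations \cite{KuMi13} and then for systems \cite{KuMi18}. For singular equations we refer to \cite{DZ,NP}, and for systems with general growth to \cite{CKW}.

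\subsubsection{The role of cancellation}
The bound \eqref{classical} cannot distinguish $\mu$ from $|\mu|$. When $p=2$ this is easily repaired: splitting the kernel gives
\begin{equation}\label{linear}
|Du|\le c\,I_{1-\beta}|I_\beta f|,\qquad0<\beta<1.
\end{equation}
The datum is now integrated before its absolute value is taken. Thus \eqref{linear} applies to distributions of order $\beta$, and it detects the structure of constrained measures. For instance, a general finite measure only yields $Du\in L^{n/(n-1),\infty}$. For a divergence-free measure, Bourgain and Brezis \cite{BB} proved that $Du\in L^{n/(n-1)}$, and Hernandez and Spector \cite{HS} that $Du\in L^{n/(n-1),1}$. Van Schaftingen \cite{VS} and Stolyarov \cite{St} extended these two results to all cocanceling constraints.

Chen, Manfredi and Spector \cite{CMS} proved a strong-type estimate for the $n$-Laplace system with divergence-free data. They asked whether such improvements extend to $p\notin\{2,n\}$, for divergence-free data or, more generally, for data that satisfy a cocanceling constraint or lie in a dimension stable space of measures.

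The obvious approach is to write $\mu=\dv F$ with $F\in L^{n/(n-1)}$ and to use Calder\'on--Zygmund theory. However, for $p<n$ this exponent lies below the duality exponent $p'$. In that range, estimates are available close to $p'$ \cite{IS,Le}, while for exponents close to $1$ they are false \cite{CT,Sch}. So the number of derivatives that can be moved inside the absolute value matters. Our first result shows that a fixed fraction of a derivative is always allowed. The notions of solution are specified in Definition \ref{def:sol}.

\begin{theorem}[Gradient potential estimates in $\R^n$]\label{thm:global}
There is $\alpha=\alpha(n,N,p)\in(0,1)$ with the following property. Let $0<\beta<\alpha$ and $f=(-\Delta)^{\beta/2}g$, where $g$ is an $\R^N$-valued Radon measure with
\begin{equation}\label{weight}
\int_{\R^n}(1+|y|)^{1-n-\beta}\,d|g|(y)<\infty.
\end{equation}
Then every weak solution of \eqref{eq} in $\R^n$ with $Du\in L^p(\R^n)$ satisfies
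\begin{equation}\label{global}
|Du|^{p-1}\le c\,I_{1-\beta}|g|\quad\text{a.e. in }\R^n,
\end{equation}
where $c=c(n,N,p,\beta)$. Moreover, for every such $f$ there exists an approximable solution of \eqref{eq} in $\R^n$ that satisfies \eqref{global}.
\end{theorem}

The same exponent $\alpha$ is used in all our main results. Every finite measure $\mu$ is covered by Theorem \ref{thm:global}, with $g=I_\beta\mu$. Hence any linear estimate for $I_\beta\mu$ can be inserted in \eqref{global}. Recall that a homogeneous differential operator $L(D)$ with constant coefficients is \emph{cocanceling} if $L(D)(\xi\delta_0)=0$ only for $\xi=0$. The divergence is the basic example.

\begin{corollary}[Bourgain--Brezis estimates]\label{cor:BB}
Let $L(D)$ be cocanceling, and let $f=\mu$ be a finite $\R^N$-valued measure on $\R^n$ with $L(D)\mu=0$. Then the solutions in Theorem \ref{thm:global} satisfy
\[
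\big\||Du|^{p-1}\big\|_{L^{\frac n{n-1},1}(\R^n)}\le c\,|\mu|(\R^n),\qquad c=c(n,N,p,L).
\]
Moreover, every weak or approximable solution in a ball $B_{2R}$ satisfies
\[
\big\||Du|^{p-1}\big\|_{L^{\frac n{n-1},1}(B_R)}\le c\,|\mu|(\R^n)+\frac cR\int_{B_{2R}}|Du|^{p-1}\,dx.
\]
\end{corollary}

The proof uses the constraint only through a bound for $I_\beta\mu$ in $L^{n/(n-\beta),1}$. It therefore applies to any class of measures that enjoys such a bound, like the dimension stable spaces of \cite{SS}. This answers the question of \cite{CMS} on the whole space and in the interior. We do not treat estimates up to the boundary.

\subsection{Setting and further main results}
In domains, the total variation is replaced by a dual H\"older norm.

\begin{definition}[Potential with cancellation]
For $\alpha\in(0,1]$, a distribution $f$ and a ball $B$, let
\[
[f]_{\alpha,B}:=\sup\big\{\langle f,\phi\rangle:\ \phi\in C_c^\infty(B;\R^N),\ [\phi]_{C^{0,\alpha}(\R^n)}\le1\big\}.
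\]
For $0<R\le\infty$ we set
\[
\bI_\alpha^f(x,R):=\int_0^R\frac{[f]_{\alpha,B_r(x)}}{r^{n-1+\alpha}}\,\frac{dr}r.
\]
\end{definition}

For a measure we have $[\mu]_{\alpha,B_r}\le r^\alpha|\mu|(B_r)$. Hence $\bI_\alpha^\mu(x,R)$ is at most the usual truncated Riesz potential $\int_0^Rr^{-n}|\mu|(B_r(x))\,dr$.

When $p$ is close to $1$, solutions need not lie in $W^{1,1}_\loc$. We call a measurable map \emph{ACL} if, on almost every line parallel to a coordinate axis, it agrees a.e.\ with a locally absolutely continuous function. Its derivatives along these lines define $Du$ almost everywhere.

\begin{definition}[Solutions]\label{def:sol}
A \emph{distributional solution} of \eqref{eq} is an ACL map $u$ such that $A(Du)\in L^1_\loc(\Omega)$ and \eqref{eq} holds in the sense of distributions. It is a \emph{weak solution} if $u\in W^{1,p}_\loc(\Omega)$. It is an \emph{approximable solution} if there are weak solutions $u_j$ with data $f_j$ such that $A(Du_j)\to A(Du)$ in $L^1_\loc(\Omega)$ and $\sup_j[f_j]_{\alpha,B}<\infty$ for every ball $B\Subset\Omega$.
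\end{definition}

The usual solutions obtained as limits of approximations (SOLA, see \cite{KuMi18}) are approximable. Note that we do not impose the condition $\limsup_j|\mu_j|(B)\le|\mu|(\overline B)$ from their definition.

\begin{theorem}[Gradient potential estimates in domains]\label{thm:local}
Let $u$ be a weak solution of \eqref{eq}, an approximable solution, or a distributional solution with $A(Du)\in W^{1-\alpha,1}_\loc(\Omega)$. If $B_R(x)\subset\Omega$ and $\bI_\alpha^f(x,R)<\infty$, then $x$ is a Lebesgue point of $A(Du)$ and
\begin{equation}\label{local}
|Du(x)|^{p-1}\le c\,\bI_\alpha^f(x,R)+c\fint_{B_R(x)}|Du|^{p-1}\,dy,
\end{equation}
where $c=c(n,N,p)$. If $\bI_\alpha^f(\cdot,r)\to0$ locally uniformly as $r\to0$, then $Du$ is continuous.
\end{theorem}

In particular, \eqref{local} contains the Riesz potential estimate for measure data, for all $1<p<\infty$. That estimate is not used in the proof. Approximable solutions are produced by the next result, which applies whenever the data are measures of locally bounded mass, however much they cancel in the limit.

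\begin{theorem}[Compactness]\label{thm:compact}
Let $\Omega$ be connected, and let $u_j$ be weak solutions with data $f_j$ such that
\[
\sup_j\big(\|A(Du_j)\|_{L^1(B)}+[f_j]_{\alpha,B}\big)<\infty\quad\text{for every ball }B\Subset\Omega.
\]
Then, along a subsequence and after adding constants, $u_j\to u$ a.e., $A(Du_j)\to A(Du)$ in $L^1_\loc(\Omega)$ and $f_j\to f$ as distributions, where $u$ is an approximable solution of \eqref{eq}. If $f=0$, then $u$ is a weak solution.
\end{theorem}

Colombo and Tione \cite{CT} constructed distributional $p$-harmonic functions that are not weak solutions, for every $p\ne2$. This cannot happen if the stress $A(Du)$ has almost one derivative in $L^1$.

\begin{theorem}[Weyl lemma]\label{thm:weyl}
Every distributional solution of $\Delta_pu=0$ with $A(Du)\in W^{1-\alpha,1}_\loc(\Omega)$ is a weak solution.
\end{theorem}

\begin{remark}[Sharpness]\label{rem:sharp}
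Unlike in the linear case, the order $\alpha$ has to be restricted. If $1<p<2$ and $p-1<\alpha\le1$, then \eqref{local} fails with every constant, even for scalar Lipschitz solutions; see Section \ref{sec:example}. Our value of $\alpha$ comes from a compactness argument and is not explicit.
\end{remark}

\subsection{Related results}
For $f=\dv F$, Breit, Cianchi, Diening, Kuusi and Schwarzacher \cite{BCDKS} bounded $A(Du)$ pointwise by a potential of the $L^{p'}$-oscillation of $F$. This detects cancellation too, but requires $f\in W^{-1,p'}_\loc$. The dual of $C^{0,\alpha}$ is contained in that space only if $\alpha\le1-n/p$, so our results are mainly of interest for $p\le n$. Existence for $F\in L^t$ with $t$ slightly below $p'$ is studied in \cite{IS,BS}.

For scalar equations with measure data, De Filippis, Kuusi and Mingione recently obtained second-order Calder\'on--Zygmund estimates \cite{DFKM1}. In the superquadratic case they also proved uniqueness, together with stability under weak convergence of the data in the presence of cancellation \cite{DFKM2}. The last assertion of Theorem \ref{thm:compact} is a counterpart of this stability result for systems and all $p>1$. We make no claim about uniqueness.

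To our knowledge, for $p\neq2$ there is no earlier pointwise gradient estimate that covers data which are neither measures nor elements of $W^{-1,p'}_\loc$.

\subsection{Approach}
Estimates for measure data usually begin by testing the equation with truncations of the solution. These are bounded but not H\"older continuous, so they cannot be paired with our data. We proceed differently, in three steps.

\textbf{Step 1:} \emph{Compactness from a defect functional.} For each ball we measure by how much the excess of the stress fails to decay. Summing these defects over disjoint balls, with weight $r^{n-1+\alpha}$, defines a functional $\cN_\alpha$. It acts as a fractional differentiability norm and turns weak convergence of stresses into strong convergence. The principle that surplus differentiability upgrades closeness in a weak norm to closeness of gradients is used, in the form of an interpolation inequality, by Diening, Kim, Lee and Nowak \cite[Section 5]{DKLN}.

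\textbf{Step 2:} \emph{A Weyl lemma at the critical exponent.} We show that distributional $p$-harmonic maps with $\cN_0<\infty$ are weak solutions. The task is to justify testing with the direction field $u/\sqrt{1+|u|^2}$. The error comes from small balls on which this field oscillates. A logarithmic estimate in the manner of Moser \cite{Mo} shows that each such ball carries a definite amount of angular energy, and the total angular energy is finite. Test functions of this radial type were used for measure data systems by Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM}.

\textbf{Step 3:} \emph{Absorption and iteration.} Letting $\alpha\to0$ in a contradiction argument, we bound the defect of a single ball by $\frac12\cN_\alpha+c[f]_\alpha$. As in \cite{KuMi18}, a degenerate and a linearized regime occur. Both terms are superadditive, so the first can be absorbed, much as in Simon's proof of the Schauder estimates \cite{Si}. The resulting excess decay estimate is summed as in \cite{DM}.

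\subsection{Some open questions}
\textbf{The optimal order.} We do not know the largest $\alpha$ for which \eqref{local} holds, nor whether the bound $p-1$ in Remark \ref{rem:sharp} is the true threshold for some $p<2$.

\textbf{Boundary estimates.} It is natural to expect Corollary \ref{cor:BB} to hold for the Dirichlet problem in smooth domains. This would require a boundary version of Step 2.

\subsection{Outline}
Section \ref{sec:2} introduces the defect functional and carries out Step 1. Section \ref{sec:3} contains the Weyl lemma of Step 2. In Section \ref{sec:4} we prove the excess decay estimate and Theorems \ref{thm:compact} and \ref{thm:weyl}. The potential estimates are proved in Section \ref{sec:5}.

\section{Preliminaries}\label{sec:2}

\subsection{Some notation}
Unless stated otherwise, constants $c$ depend only on $n,N,p$. Balls are open, $r_B$ is the radius of $B$, and $tB$ is the concentric ball of radius $tr_B$. We write $(V)_B=\fint_BV$ and define the excess
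\[
E(V;B):=\fint_B|V-(V)_B|.
\]
Recall that $E(V;B)\le2\fint_B|V-P|$ for every constant $P$. We denote by $\varrho_\tau$ a standard mollifier supported in $B_\tau$. A \emph{line} is always parallel to a coordinate axis. We fix
\[
q:=\frac{2n}{2n-1},\qquad s:=\max\Big\{1,\frac1{p-1}\Big\},\qquad G:=A^{-1},
\]
and note that $|G(\xi)|=|\xi|^{1/(p-1)}\le1+|\xi|^s$.

If $B^1,\dots,B^k\subset B$ are disjoint balls, then
\begin{equation}\label{superadd}
\sum_i[f]_{\alpha,B^i}\le2[f]_{\alpha,B}.
\end{equation}
Indeed, if $\phi_i\in C_c^\infty(B^i)$ have H\"older seminorm at most $1$, then their sum has seminorm at most $2$, because at most two terms contribute to any difference of its values.

\subsection{Absolute continuity on lines}
Products of ACL maps, and their compositions with piecewise $C^1$ locally Lipschitz functions, are ACL and obey the usual rules of differentiation. An ACL map with $Du\in L^t_\loc$, $t\ge1$, belongs to $W^{1,t}_\loc$. For bounded maps this follows by integrating by parts along lines. In general it follows by truncation and Poincar\'e's inequality.

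\begin{lemma}\label{lem:ACL}
Let $\Omega$ be connected and let $v_j$ be ACL. Suppose that $Z$ is measurable and $Dv_j\to Z$ in $L^1_\loc(\ell\cap\Omega)$ for almost every line $\ell$. Then, after adding constants, $v_j$ converges a.e.\ to an ACL map $v$ with $Dv=Z$.
\end{lemma}

\begin{proof}
Let $Q\Subset\Omega$ be a coordinate cube. Join $x,y\in Q$ by the polygon that changes one coordinate at a time. By Fubini's theorem, for almost every pair $(x,y)$ the difference $v_j(x)-v_j(y)$ is the integral of $Dv_j$ along this polygon, and these integrals converge. Fixing a suitable $y$, we see that $v_j-v_j(y)$ converges a.e.\ in $Q$. For two overlapping cubes, the difference of the subtracted constants converges. Hence one sequence of constants works in all of $\Omega$. Finally, on almost every line the functions converge a.e.\ and their derivatives converge in $L^1_\loc$. This gives the remaining claims.
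\end{proof}

\subsection{Decay estimates for regular data}

\begin{lemma}\label{lem:decay}
There is $\theta=\theta(n,N,p)\in(0,1/2]$ such that the following holds for every ball $B$.
\begin{enumerate}
\item If $u$ is a weak solution of \eqref{eq} in $B$ with $f\in L^\infty(B)$ and $V=A(Du)\in L^1(B)$, then
\[
E(V;\theta B)\le\tfrac18E(V;B)+c\,r_B\|f\|_{L^\infty(B)}.
\]
\item Let $|e|=1$ and $v\in W^{1,1}_\loc(B)$. If $W=DA(e)Dv\in L^1(B)$ and $\dv W=0$, then $E(W;\theta B)\le\frac18E(W;B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Integrating in the direction $x_1$, write $f=-\dv F$ in $B$ with $\|F\|_\infty\le r_B\|f\|_\infty$. Let $\nu=\min\{2,p'\}$, $B'=\frac12B$, $P=(V)_B$ and $\varphi(t)=(|P|+t)^{p'-2}t^2$. We use two results of \cite{BCDKS}, numbered as in the arXiv version; they build on \cite{DKS}. By Proposition 2.1 there, for every $\delta\in(0,1)$ there are $\theta_\delta\in(0,1)$ and $c_\delta$ with
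\[
\Big(\fint_{\theta_\delta B'}|V-(V)_{\theta_\delta B'}|^\nu\Big)^{1/\nu}\le\delta\Big(\fint_{B'}|V-(V)_{B'}|^\nu\Big)^{1/\nu}+c_\delta\|F\|_\infty.
\]
By Corollary 2.5 there, and the pointwise equivalence used in its proof,
\[
\fint_{B'}\varphi(|V-P|)\le c\,\varphi\big(E(V;B)+\|F\|_\infty\big).
\]
Since $\varphi(\tau t)\ge\tau^\nu\varphi(t)$ for $\tau\ge1$, the second estimate yields
\[
\Big(\fint_{B'}|V-P|^\nu\Big)^{1/\nu}\le c\,E(V;B)+c\|F\|_\infty.
\]
Choosing $\delta$ small gives (1) with $\theta=\theta_\delta/2$. By iteration, $\theta$ may be replaced by any of its powers.

(2) The tensor $DA(e)$ is symmetric, with eigenvalues $1$ and $p-1$. Thus $v$ solves an elliptic system with constant coefficients. It is smooth, and $E(W;tB)\le c\,t\,E(W;B)$ for $t\le1/2$. It suffices to replace $\theta$ by a high enough power.
\end{proof}

\subsection{The defect functional}
From now on, $\theta$ is fixed as in Lemma \ref{lem:decay}.

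\begin{definition}
For $V\in L^1(B)$, the \emph{defect} of $V$ in $B$ is
\[
d(V;B):=\big(E(V;\theta B)-\tfrac12E(V;B)\big)_+.
\]
For $U$ open, $V\in L^1_\loc(U)$ and $\alpha\ge0$, let
\[
\cN_\alpha(V;U):=\sup\sum_ir_{B^i}^{\,n-1+\alpha}\,d(V;B^i),
\]
where the supremum runs over finite families of disjoint balls $B^i\Subset U$.
\end{definition}

The functional $\cN_\alpha$ does not change when a constant is added to $V$. It is monotone in $U$ and superadditive over disjoint open sets. Since the defect is continuous in the radius,
\begin{equation}\label{single}
r_B^{\,n-1+\alpha}d(V;B)\le\cN_\alpha(V;B)\qquad\text{if }V\in L^1(B).
\end{equation}
If $V_j\to V$ in $L^1_\loc(U)$ and $\alpha_j\to\alpha$, then
\begin{equation}\label{lsc}
\cN_\alpha(V;U)\le\liminf_j\cN_{\alpha_j}(V_j;U).
\end{equation}

Given $R>0$ and $V\in L^1(B_R(x))$, we set $r_k=\theta^kR$ and
\[
E_k(x)=E(V;B_{r_k}(x)),\quad d_k(x)=d(V;B_{r_k}(x)),\quad m_k(x)=(V)_{B_{r_k}(x)}.
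\]
By definition,
\begin{equation}\label{rec}
E_{k+1}\le\tfrac12E_k+d_k,\qquad|m_{k+1}-m_k|\le\theta^{-n}E_k.
\end{equation}
Summing gives $\sum_{l=k}^KE_l\le2E_k+2\sum_{l=k}^{K-1}d_l$, and hence
\begin{equation}\label{averages}
\fint_{B_r(x)}|V|\le c\fint_{B_R(x)}|V|+c\sum_{k:\,r_k\ge r}d_k(x),\qquad0<r\le R.
\end{equation}

To control integrals along lines, we use the norm
\[
\|F\|_{X(B)}:=\sum_{i=1}^n\int_{\R^{n-1}}\Big(\int_\R|F|^s\mathbf 1_B\,dx_i\Big)^{1/s}d\hat x_i,
\]
where $\hat x_i$ stands for the variables other than $x_i$. Note that $L^s(B)$ embeds into $X(B)$.

\begin{lemma}\label{lem:pack}
Let $0\le\alpha\le\frac1{4s}$, $V\in L^1(B_{2R})$ and $\cN=\cN_\alpha(V;B_{2R})$. Then
\begin{equation}\label{pack}
\begin{gathered}
\|d_k\|_{L^1(B_R)}\le c\,r_k^{1-\alpha}\cN,\qquad\|d_k\|_{L^q(B_R)}\le c\,r_k^{1/2-\alpha}\cN,\\
\|d_k\|_{X(B_R)}\le c\,r_k^{1/s-\alpha}\cN.
\end{gathered}
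\end{equation}
Moreover,
\begin{equation}\label{RH}
\Big(\fint_{B_R}|V|^q\Big)^{1/q}\le c\fint_{B_{2R}}|V|+c\,R^{1-n-\alpha}\cN.
\end{equation}
\end{lemma}

\begin{proof}
Consider a grid of cubes $Q$ of side $r_k$, and let $D_Q=\sup_{Q\cap B_R}d_k$. Split the grid into $3^n$ classes so that distinct cubes of one class have distance at least $2r_k$. Balls of radius $r_k$ centered in distinct cubes of one class are disjoint. Therefore
\[
\sum_QD_Q\le3^nr_k^{1-n-\alpha}\cN.
\]
The three norms of $\mathbf 1_Q$ are at most $r_k^n$, $r_k^{n-1/2}$ and $nr_k^{n-1+1/s}$, respectively. The triangle inequality gives \eqref{pack}. Letting $r\to0$ in \eqref{averages} and using \eqref{pack}, we obtain \eqref{RH}.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $\Omega$ be connected and $0\le\alpha_j\le\frac1{4s}$. Suppose that
\[
\sup_j\big(\|V_j\|_{L^1(B)}+\cN_{\alpha_j}(V_j;B)\big)<\infty\quad\text{for every ball }B\Subset\Omega.
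\]
Then a subsequence converges to some $V$ in $L^q_\loc(\Omega)$, and in $L^s_\loc(\ell\cap\Omega)$ for almost every line $\ell$. If $V_j=A(Du_j)$ with ACL maps $u_j$, then $V=A(Du)$ for an ACL map $u$, and $u_j\to u$ a.e.\ after adding constants.
\end{lemma}

\begin{proof}
By \eqref{RH}, a subsequence converges weakly in $L^q_\loc(\Omega)$. Fix a ball $B_{2R}\Subset\Omega$, let $Y=L^q(B_R)\cap X(B_R)$, and mark the quantities in \eqref{rec} that belong to $V_j$ by a superscript $j$. For each $k$, the averages $m_k^j$ converge pointwise and boundedly in $B_R$ as $j\to\infty$, and so in $Y$.

By \eqref{pack}, the norms $\|d_k^j\|_Y$ decay geometrically in $k$, uniformly in $j$. By \eqref{rec}, the same is true of $\|E_k^j\|_Y$. Since $|V_j-m_k^j|\le c\sum_{l\ge k}E_l^j$ a.e., we get $\sup_j\|V_j-m_k^j\|_Y\to0$ as $k\to\infty$. Thus $V_j$ is a Cauchy sequence in $Y$. Passing to a diagonal subsequence gives convergence on almost every line.

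Because $|G(\xi)|\le1+|\xi|^s$, Vitali's theorem shows that $G(V_j)\to G(V)$ in $L^1_\loc(\ell\cap\Omega)$ for almost every line $\ell$. The last claim follows from Lemma \ref{lem:ACL}.
\end{proof}

\section{A Weyl lemma for homogeneous systems}\label{sec:3}

This section is devoted to the following result.

\begin{proposition}\label{prop:weyl}
Let $u$ be a distributional solution of $\Delta_pu=0$ in $\Omega$, and let $V=A(Du)$. If $\cN_0(V;B)<\infty$ for every ball $B\Subset\Omega$, then $u\in W^{1,p}_\loc(\Omega)$.
\end{proposition}

Throughout the section, $u$ is as in this proposition and $\cN(U):=\cN_0(V;U)$. We set
\[
w:=\sqrt{1+|u|^2},\qquad h:=\frac uw,\qquad\sigma:=V:Dh.
\]
We call $\sigma$ the \emph{angular energy}. Since $\partial_iw=h\cdot\partial_iu$ and $w\,Dh=Du-h\otimes Dw$, we have $|Dw|\le|Du|$, $|Dh|\le|Du|/w$ and
\begin{equation}\label{sigma}
\sigma=|Du|^{p-2}\,\frac{|Du|^2-|Dw|^2}w\ge|Du|^{p-2}\,w\,|Dh|^2\ge0.
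\end{equation}
These expressions are understood to vanish where $Du=0$.

A \emph{profile} is a bounded, Lipschitz, piecewise $C^1$ function $\psi:[1,\infty)\to\R$. By \eqref{sigma}, the map $\Theta=\psi(w)h$ satisfies
\begin{equation}\label{key}
V:D\Theta=\big(\psi(w)-w\psi'(w)\big)\sigma+\psi'(w)|Du|^p.
\end{equation}
We call $\psi$ \emph{admissible} if $V:D\Theta\in L^1_\loc(\Omega)$ and $\int V:D(\eta\Theta)=0$ for every Lipschitz function $\eta$ with compact support in $\Omega$. Admissible profiles form a linear space. Admissibility is a local property, by a partition of unity. So in local arguments we may rescale the variable $x$ and assume that $B_3\Subset\Omega$ and that $\eta$ is supported in $B_1$.

\subsection{A covering lemma}
We fix
\[
\kappa:=\tfrac12\min\{1,p-1\},\qquad m:=n-1-\kappa>0.
\]

\begin{lemma}\label{lem:cover}
Let $B_3\Subset\Omega$ and $M=\cN(B_3)+\|V\|_{L^1(B_3)}$. Let $0\le H\in L^1(B_2)$ and $\eps>0$. For all large $\lambda$ there are at most countably many balls $B^i=B_{\rho_i}(x_i)$ with $x_i\in B_1$ and $\rho_i\le1/100$, each labelled light or heavy, and a function $0\le\zeta\le1$ that equals $1$ outside $\bigcup_i2B^i$, with the following properties.
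\begin{enumerate}
\item $\lambda\sum_i\rho_i^m\le cM$ and $\big(\fint_{2B^i}|V|^q\big)^{1/q}\le c_0\lambda\rho_i^{-\kappa}$, where $c_0=c_0(n,N,p)\ge1$.
\item Light balls satisfy $\int_{4B^i}H\le\eps\lambda\rho_i^m$, and $\lambda\sum_{\mathrm{heavy}}\rho_i^m\to0$ as $\lambda\to\infty$.
\item Let $\phi=\eta\,\psi(w)h$, where $\psi$ is a profile and $\eta$ is Lipschitz with compact support in $B_1$. Then $\zeta V:D\phi$ is integrable, and
\begin{equation}\label{cost}
\Big|\int\zeta V:D\phi\Big|\le\sum_i\frac2{\rho_i}\inf_{\xi\in\R^N}\int_{2B^i}|V|\,|\phi-\xi|.
\end{equation}
\end{enumerate}
\end{lemma}

By (1), as $\lambda\to\infty$ we have $\sup_i\rho_i\to0$ and $\zeta\to1$ in measure. Also by (1), the $i$-th term in \eqref{cost} is at most $c\|\phi\|_\infty\lambda\rho_i^m$.

\begin{proof}
\emph{The bad set.} Let $\lambda\ge M$ satisfy $(M/\lambda)^{1/m}\le10^{-4}$. Let $\Sigma$ be the set of $x\in B_1$ such that $\cN(B_r(x))>\lambda r^m$ for some $r\le1$. All such radii are at most $10^{-4}$. For $x\in\Sigma$, let $r(x)$ be such a radius that exceeds half of their supremum. For $x\in B_1\setminus\Sigma$, put $r(x)=0$.

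If $2r(x)\le r\le1$ and $r>0$, then $\cN(B_r(x))\le\lambda r^m$. Hence $d(V;B_r(x))\le\lambda r^{-\kappa}$ by \eqref{single}. Using first \eqref{averages} with $R=1$ and then \eqref{RH}, we find
\begin{equation}\label{growth}
\Big(\fint_{B_r(x)}|V|^q\Big)^{1/q}\le c\lambda r^{-\kappa}\qquad\text{for }2r(x)\le r\le\tfrac12,\ r>0.
\end{equation}

Let $U\subset B_1\setminus\Sigma$ be measurable. With $R=1$ we have $d_k\le\lambda\theta^{-k\kappa}$ on $U$. Since $\kappa(p'-1)\le1/2$, \eqref{pack} gives
\[
\int_Ud_k^{p'}\le c\,(\lambda\theta^{-k\kappa})^{p'-1}\theta^kM\le c\,\lambda^{p'-1}M\theta^{k/2}.
\]
By \eqref{averages}, it follows that
\begin{equation}\label{Vstar}
V^*:=\sup_{r\le1}\fint_{B_r(\cdot)}|V|\in L^{p'}(U).
\end{equation}

\emph{The balls.} Call $x\in\Sigma$ heavy if $\int_{B_{20r(x)}(x)}H>\eps\lambda r(x)^m$, and light otherwise. By Vitali's covering lemma, there are light points $x_i$ such that the balls $B_{r(x_i)}(x_i)$ are disjoint and the balls $B^i$ of radius $\rho_i=5r(x_i)$ cover all light points. Likewise, there are heavy points $x_i$ such that the balls $B_{20r(x_i)}(x_i)$ are disjoint and the balls $B^i$ of radius $\rho_i=100r(x_i)$ cover all heavy points.

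Property (1) follows from \eqref{growth} and from the superadditivity of $\cN$, applied to each of the two families. The bound for light balls in (2) holds by construction. For the heavy balls we have $\lambda\sum\rho_i^m\le c\eps^{-1}\int_SH$, where $S$ is their union. Since $|S|\le cM/\lambda$, this tends to zero.

\emph{The cutoff.} We use the partition of unity of Harvey and Polking \cite{HP}, in a Lipschitz form. Enumerate all the balls so that $\rho_i$ is nonincreasing, and let
\begin{gather*}
\chi_i=\min\{1,(2-|x-x_i|/\rho_i)_+\},\\
\omega_i=\max_{l\le i}\chi_l-\max_{l<i}\chi_l,\qquad\zeta=1-\sum_i\omega_i,
\end{gather*}
where an empty maximum is $0$. Then $\omega_i$ vanishes outside $2B^i$ and $|D\omega_i|\le2/\rho_i$. As $\sum_i\rho_i^{n-1}<\infty$, we have $\zeta\in W^{1,1}_\loc$ and $D\zeta=-\sum_iD\omega_i$. Moreover, $\zeta=0$ on $\Sigma$.

Apply \eqref{Vstar} to $U=B_1\cap\{\zeta>0\}$. It shows that $Du$, and hence $D\phi$, lies in $L^p(U)$. So $\zeta\phi$ is a bounded ACL map with compact support and integrable gradient. Thus it belongs to $W^{1,1}$. For $\tau<1/8$, the field $V_\tau=V*\varrho_\tau$ is smooth and divergence-free in $B_2$. Therefore
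\[
\int\zeta V_\tau:D\phi=\sum_i\int V_\tau:(\phi\otimes D\omega_i).
\]
We let $\tau\to0$. The left-hand side converges because $|V_\tau|\le cV^*\in L^{p'}(U)$. Each term on the right converges, and it is bounded by $c\|\phi\|_\infty\lambda\rho_i^m$ uniformly in $\tau$. To see this bound, apply \eqref{growth} at $x_i$ with $r=3\max\{\rho_i,\tau\}$, which gives $\int_{2B^i}|V_\tau|\le c\lambda\rho_i^{n-\kappa}$. Hence the identity holds with $V$ in place of $V_\tau$. Finally, $\int V:(\xi\otimes D\omega_i)=0$ for every constant $\xi$, because $\dv V=0$. This proves \eqref{cost}.
\end{proof}

\subsection{Energy estimates}

\begin{lemma}\label{lem:energy}
We have $\sigma\in L^1_\loc(\Omega)$, and $w^{-1-\gamma}|Du|^p\in L^1_\loc(\Omega)$ for all $\gamma\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\Theta=\psi(w)h$, where $\psi(t)=1$ or $\psi(t)=2-t^{-\gamma}$. In both cases $\psi-t\psi'\ge0$ and $\psi'\ge0$. By \eqref{key}, $V:D\Theta$ equals $\sigma$ in the first case and is at least $\gamma w^{-1-\gamma}|Du|^p$ in the second. For $0\le\eta\le1$, Lemma \ref{lem:cover} with $H=0$ gives
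\[
\int\zeta\eta\,V:D\Theta\le cM+2\int|V||D\eta|.
\]
Let $\lambda\to\infty$ and use Fatou's lemma.
\end{proof}

\subsection{Admissible test functions}

\begin{lemma}\label{lem:crit}
Let $\psi$ be a profile such that $\Theta=\psi(w)h$ satisfies $V:D\Theta\in L^1_\loc(\Omega)$, and let $0\le H\in L^1_\loc(\Omega)$. Suppose that for every $\delta>0$ there is $\eps>0$ with the following property: whenever $B$ is a ball of radius $\rho$ with $2B\Subset\Omega$, and $t>0$ satisfies
\begin{equation}\label{hyp}
\Big(\fint_B|V|^q\Big)^{1/q}\le t,\qquad\int_{2B}H\le\eps\,t\rho^{n-1},
\end{equation}
then
\begin{equation}\label{concl}
\inf_{\xi\in\R^N}\fint_B|V|\,|\Theta-\xi|\le\delta t.
\end{equation}
Then $\psi$ is admissible.
\end{lemma}

\begin{proof}
The hypothesis is preserved when $x$ is rescaled, provided $H$ is multiplied by a suitable constant. Fix $\delta$, take the corresponding $\eps$, and apply Lemma \ref{lem:cover} to $\phi=\eta\Theta$. If $B^i$ is light, then \eqref{hyp} holds for $B=2B^i$ and $t=c_0\lambda\rho_i^{-\kappa}$. Since $\eta$ is Lipschitz, \eqref{concl} shows that the $i$-th term in \eqref{cost} is at most $C(\delta+\rho_i)\lambda\rho_i^m$, where $C$ depends only on $n,N,p,\psi,\eta$. The sum of the heavy terms tends to zero as $\lambda\to\infty$. In the limit we get $|\int V:D\phi|\le C\delta M$, and $\delta$ is arbitrary.
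\end{proof}

Under \eqref{hyp}, H\"older's inequality gives, for $|\xi|\le\|\Theta\|_\infty$,
\begin{equation}\label{holder}
\fint_B|V|\,|\Theta-\xi|\le t\,(2\|\Theta\|_\infty)^{1/q}\Big(\fint_B|\Theta-\xi|\Big)^{1/q'}.
\end{equation}

\begin{lemma}\label{lem:compsupp}
Every profile with compact support is admissible.
\end{lemma}

\begin{proof}
Let $\psi$ be supported in $[1,k]$, and let $H=|Du|^p\mathbf 1_{\{w\le k\}}$. By Lemma \ref{lem:energy}, $H\in L^1_\loc$. With constants $C$ that depend on $\psi$, we have
\[
|V:D\Theta|+|D\Theta|^p+(|V||\Theta|)^{p'}\le CH.
\]
Assume \eqref{hyp}, so that $\fint_BH\le c\,\eps t/\rho$. If $t\rho^{p-1}\ge1$, then
\[
\fint_B|V||\Theta|\le C(\eps t/\rho)^{1/p'}=C\eps^{1/p'}\,t\,(t\rho^{p-1})^{-1/p}\le C\eps^{1/p'}t.
\]
If $t\rho^{p-1}<1$, then Poincar\'e's inequality yields
\[
\fint_B|\Theta-(\Theta)_B|\le C\rho\,(\eps t/\rho)^{1/p}\le C\eps^{1/p},
\]
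and we use \eqref{holder}. In both cases \eqref{concl} holds for small $\eps$, so Lemma \ref{lem:crit} applies.
\end{proof}

The next lemma is the main point of the section.

\begin{lemma}\label{lem:const}
The profile $\psi\equiv1$ is admissible.
\end{lemma}

\begin{proof}
We check the hypothesis of Lemma \ref{lem:crit} for $\Theta=h$ and $H=\sigma$. Assume \eqref{hyp}, and let
\[
b:=\rho\,(\eps t)^{1/(p-1)},\qquad\Lambda:=\frac{\log(1/\eps)}{p-1}.
\]
We take $\eps$ so small that $\Lambda\ge8$.

\emph{A logarithmic estimate.} By Lemma \ref{lem:compsupp}, the profile
\[
\psi_k(w)=\big((b+w)^{1-p}-(b+k)^{1-p}\big)_+
\]
is admissible. On $\{w<k\}$ we have $-\psi_k'=(p-1)(b+w)^{-p}$ and $\psi_k-w\psi_k'\le p\,b^{1-p}$. Let $\eta$ be a cutoff between $B$ and $2B$ with $|D\eta|\le c/\rho$. Testing with $\eta^p\psi_k(w)h$ and using \eqref{key}, we get
\[
(p-1)\int_{\{w<k\}}\frac{\eta^p|Du|^p}{(b+w)^p}\le p\,b^{1-p}\int_{2B}\sigma+p\int_{\{w<k\}}\frac{\eta^{p-1}|Du|^{p-1}}{(b+w)^{p-1}}|D\eta|.
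\]
The left-hand side is finite by Lemma \ref{lem:energy}, and $b^{1-p}\int_{2B}\sigma\le\rho^{n-p}$ by \eqref{hyp}. We use Young's inequality and let $k\to\infty$ to obtain
\begin{equation}\label{log}
\fint_B\frac{\rho^p|Du|^p}{(b+w)^p}\le c.
\end{equation}
In particular, $z=\log(1+w/b)$ satisfies $\fint_B\rho^p|Dz|^p\le c$ and $\fint_B|z-(z)_B|\le c$.

\emph{Case 1: $(z)_B\le\Lambda/2$.} The set $B\cap\{z>3\Lambda/4\}$ has measure at most $c|B|/\Lambda$. On its complement in $B$ we have
\[
\Big(\frac{b+w}\rho\Big)^{p-1}\le\eps t\,e^{3(p-1)\Lambda/4}=\eps^{1/4}t.
\]
Using \eqref{hyp} on the first set and \eqref{log} on the second, we find
\[
\fint_B|V|\le c\,t\,\big(\Lambda^{-1/q'}+\eps^{1/4}\big).
\]
For small $\eps$ this gives \eqref{concl} with $\xi=0$.

\emph{Case 2: $(z)_B>\Lambda/2$.} Let $\chi=\min\{1,(8z/\Lambda-1)_+\}$. Since $\chi=1$ where $z\ge\Lambda/4$,
\begin{equation}\label{chi}
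\fint_B(1-\chi)\le\frac c\Lambda,\qquad\fint_B\rho^p|D\chi|^p\le\frac c{\Lambda^p}.
\end{equation}
On $\{\chi>0\}$ we have $b+w\ge be^{\Lambda/8}\ge2b$, and so $w\ge\frac12(b+w)\ge\frac12be^{\Lambda/8}$. Hence \eqref{log} and \eqref{hyp} give
\begin{equation}\label{two}
\fint_B\frac{\rho^p|Du|^p}{w^p}\mathbf 1_{\{\chi>0\}}\le c,\qquad\fint_B\frac{\rho^p\sigma}{w^{p-1}}\mathbf 1_{\{\chi>0\}}\le c\,\eps^{1/8}.
\end{equation}
For every $\tau\in(0,1)$ we have the pointwise inequality
\[
|Dh|^p\le\tau^p\frac{|Du|^p}{w^p}+\tau^{-2}\frac\sigma{w^{p-1}}.
\]
Indeed, if $|Dh|>\tau|Du|/w$, then \eqref{sigma} gives $\sigma w^{1-p}\ge\tau^2(|Du|/w)^p\ge\tau^2|Dh|^p$. We choose $\tau=\eps^{1/32}$. By \eqref{chi} and \eqref{two},
\[
\fint_B\rho^p|D(\chi h)|^p\le c\,\big(\Lambda^{-p}+\eps^{p/32}+\eps^{1/16}\big).
\]
By Poincar\'e's inequality and \eqref{chi}, the quantity $\fint_B|h-(\chi h)_B|$ tends to zero with $\eps$, uniformly in $B$ and $t$. Now \eqref{holder} gives \eqref{concl}.
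\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weyl}]
By Lemmas \ref{lem:compsupp} and \ref{lem:const}, every profile that is eventually constant is admissible. Let $(P_\gamma)$ denote the assertion $w^{\gamma-1}|Du|^p\in L^1_\loc(\Omega)$, and let $\gamma_0=\frac{p-1}{pn}$. Lemma \ref{lem:energy} gives $(P_{-\gamma_0/2})$.

Suppose that $(P_\gamma)$ holds for some $\gamma\ge-\gamma_0/2$, and let $\bar\gamma=\min\{1,\gamma+\gamma_0\}>0$. Then $w^{(p-1+\gamma)/p}\in W^{1,p}_\loc\subset L^{pn/(n-1)}_\loc$. By the choice of $\gamma_0$,
\[
p-1+\gamma+p\gamma_0\le\frac n{n-1}(p-1+\gamma).
\]
Thus Young's inequality shows that
\[
|V|w^{\bar\gamma}\le w^{\gamma-1}|Du|^p+w^{p-1+\gamma+p\gamma_0}\in L^1_\loc(\Omega).
\]
The profile $\psi(w)=\min\{w,k\}^{\bar\gamma}$ satisfies $\psi-w\psi'\ge0$. So for $\eta\ge0$, \eqref{key} yields
\[
\bar\gamma\int_{\{w<k\}}\eta\,w^{\bar\gamma-1}|Du|^p\le\int|V|w^{\bar\gamma}|D\eta|.
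\]
Letting $k\to\infty$ proves $(P_{\bar\gamma})$. After finitely many steps we reach $(P_1)$, which says that $Du\in L^p_\loc(\Omega)$.
\end{proof}

\section{Excess decay under distributional data}\label{sec:4}

The following lemma fixes the exponent $\alpha$ of our main results.

\begin{lemma}\label{lem:one}
There are $\alpha\in(0,\frac1{4s}]$ and $c$, depending only on $n,N,p$, with the following property. If $u$ is a distributional solution of \eqref{eq} in a ball $B$ and $V=A(Du)\in L^1(B)$, then
\[
r_B^{\,n-1+\alpha}d(V;B)\le\tfrac12\cN_\alpha(V;B)+c\,[f]_{\alpha,B}.
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $u(x_0+r_B\,\cdot)/r_B$ multiplies all three terms by $r_B^{1-n-\alpha}$. So we may assume that $B=B_1$. Let $K=4\theta^{-n}$, so that $d(V;B)\le\frac K2E(V;B)$. It suffices to find $\alpha$ and $\eps>0$ such that
\begin{equation}\label{claim}
\cN_\alpha(V;B)\le K\,E(V;B)\ \text{ and }\ [f]_{\alpha,B}\le\eps\,E(V;B)\quad\Longrightarrow\quad d(V;B)=0.
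\end{equation}
Indeed, if one of the two assumptions in \eqref{claim} fails, then the lemma holds with $c=K/\eps$.

Suppose that there are no such $\alpha$ and $\eps$. After multiplying the solutions by constants, we obtain $\alpha_j\to0$ and distributional solutions $u_j$ with stresses $V_j$ and data $f_j$ such that
\begin{equation}\label{contra}
E(V_j;B)=1,\quad\cN_{\alpha_j}(V_j;B)\le K,\quad[f_j]_{\alpha_j,B}\to0,\quad E(V_j;\theta B)>\tfrac12.
\end{equation}
In particular, $f_j\to0$ as distributions. Let $P_j=(V_j)_B$ and $W_j=V_j-P_j$. By Lemma \ref{lem:comp}, along a subsequence we have $W_j\to W$ in $L^q_\loc(B)$, and in $L^s_\loc$ on almost every line. By \eqref{contra}, \eqref{lsc} and Fatou's lemma,
\[
\dv W=0,\qquad\cN_0(W;B)\le K,\qquad E(W;B)\le2,\qquad E(W;\theta B)\ge\tfrac12.
\]
We will show that $E(W;\theta B)\le\frac18E(W;B)$, which is a contradiction. After passing to a further subsequence, one of two cases occurs.

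\emph{The degenerate case: $P_j\to P$.} By Lemma \ref{lem:comp}, $P+W=A(Du)$ for an ACL map $u$. By Proposition \ref{prop:weyl}, $u$ is a weak solution of $\Delta_pu=0$ in $B$. Now apply Lemma \ref{lem:decay}(1).

\emph{The linearized case: $t_j:=|P_j|\to\infty$ and $e_j:=P_j/t_j\to e$.} The ACL maps $v_j(x)=t_j^{1-1/(p-1)}\big(u_j(x)-G(P_j)x\big)$ satisfy
\[
Dv_j=t_j\big(G(e_j+W_j/t_j)-G(e_j)\big).
\]
The map $G$ is smooth away from the origin. Hence $|Dv_j|\le c|W_j|$ where $|W_j|\le t_j/2$. Elsewhere, $|Dv_j|\le c\,t_j(|W_j|/t_j)^s\le c|W_j|^s$ once $t_j\ge1$. By Vitali's theorem, $Dv_j\to DG(e)W$ in $L^1_\loc$ on almost every line. Lemma \ref{lem:ACL} provides an ACL map $v$ with $Dv=DG(e)W\in L^1(B)$, so $v\in W^{1,1}_\loc(B)$. Since $G(e)=e$, we have $W=DA(e)Dv$. Now apply Lemma \ref{lem:decay}(2).
\end{proof}

\begin{proposition}[Excess decay]\label{prop:decay}
Let $u$ belong to one of the three classes of solutions in Theorem \ref{thm:local}, and let $V=A(Du)$. Then for every ball $B\Subset\Omega$,
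\begin{equation}\label{Nf}
\cN_\alpha(V;B)\le c\,[f]_{\alpha,B}.
\end{equation}
In particular,
\begin{equation}\label{excess}
E(V;\theta B)\le\frac12E(V;B)+c\,\frac{[f]_{\alpha,B}}{r_B^{\,n-1+\alpha}}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{single}, it suffices to prove \eqref{Nf}. We sum Lemma \ref{lem:one} over disjoint balls $B^i\Subset B$. By \eqref{superadd} and the superadditivity of $\cN_\alpha$, every distributional solution satisfies
\[
\cN_\alpha(V;B)\le\tfrac12\cN_\alpha(V;B)+2c\,[f]_{\alpha,B}.
\]
Hence \eqref{Nf} holds whenever $\cN_\alpha(V;B)<\infty$. We now treat the three classes in turn.

\emph{Weak solutions.} For small $\tau>0$, let $u_\tau\in u+W^{1,p}_0(B)$ solve $-\Delta_pu_\tau=f_\tau$, where $f_\tau=f*\varrho_\tau=-\dv(V*\varrho_\tau)$. Since $V*\varrho_\tau\to V$ in $L^{p'}(B)$, testing with $u_\tau-u$ and using monotonicity shows that $u_\tau\to u$ in $W^{1,p}(B)$. Thus $A(Du_\tau)\to V$ in $L^1(B)$. Lemma \ref{lem:decay}(1) gives
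\[
d(A(Du_\tau);B')\le c\,r_{B'}\|f_\tau\|_{L^\infty(B)}\qquad\text{for all balls }B'\subset B.
\]
Therefore $\cN_\alpha(A(Du_\tau);B)<\infty$, and \eqref{Nf} holds for $u_\tau$. For $t<1$ and small $\tau$ we conclude that
\[
\cN_\alpha(A(Du_\tau);tB)\le c\,[f_\tau]_{\alpha,tB}\le c\,[f]_{\alpha,B}.
\]
Let $\tau\to0$, using \eqref{lsc}, and then let $t\to1$.

\emph{Approximable solutions.} By the previous case and \eqref{lsc}, we have $\cN_\alpha(V;B)\le c\sup_j[f_j]_{\alpha,B}<\infty$.

\emph{Solutions with $V\in W^{1-\alpha,1}_\loc$.} Every ball $B'\Subset\Omega$ satisfies
\[
r_{B'}^{\,n-1+\alpha}d(V;B')\le c\int_{B'}\int_{B'}\frac{|V(x)-V(y)|}{|x-y|^{n+1-\alpha}}\,dx\,dy.
\]
The right-hand side is superadditive, so again $\cN_\alpha(V;B)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
By Proposition \ref{prop:decay}, all defects of $V=A(Du)$ vanish. By \eqref{averages}, $V$ is locally bounded. Hence $u\in W^{1,\infty}_\loc(\Omega)$.
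\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
By \eqref{Nf}, Lemma \ref{lem:comp} applies to $V_j=A(Du_j)$ and gives the stated convergence. The limit is an approximable solution by definition. If $f=0$, then all its defects vanish by \eqref{Nf}, and we conclude as in the previous proof.
\end{proof}

\section{Potential estimates with cancellation}\label{sec:5}

\subsection{Estimates in domains}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $V=A(Du)$. We use the notation of \eqref{rec} with $r_k=\theta^kR/2$. By \eqref{excess},
\[
d_k(x)\le c\,\frac{[f]_{\alpha,B_{r_k}(x)}}{r_k^{\,n-1+\alpha}}\le c\int_{r_k}^{2r_k}\frac{[f]_{\alpha,B_r(x)}}{r^{n-1+\alpha}}\,\frac{dr}r.
\]
The intervals $(r_k,2r_k)$ are disjoint. Together with \eqref{rec}, this gives
\begin{equation}\label{tail}
\sum_{l\ge k}d_l(x)\le c\,\bI^f_\alpha(x,2r_k),\qquad\sum_{l\ge k}E_l(x)\le2E_k(x)+c\,\bI_\alpha^f(x,2r_k).
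\end{equation}
Hence $E_k(x)\to0$ and the averages $m_k(x)$ converge. So $x$ is a Lebesgue point of $V$, with value $V(x)=\lim_km_k(x)$. Letting $r\to0$ in \eqref{averages} proves \eqref{local}.

Now suppose that $\bI_\alpha^f(\cdot,r)\to0$ locally uniformly. Given a compact set, choose $R$ so small that $\bI_\alpha^f(\cdot,R)\le1$ on it. On this set the $d_k$ are bounded and tend to zero uniformly. By \eqref{rec}, $E_k\to0$ uniformly. By \eqref{tail}, the continuous maps $m_k$ converge uniformly to $V$. Hence $Du=G(V)$ is continuous.
\end{proof}

\subsection{Estimates on the whole space}

\begin{lemma}\label{lem:riesz}
Let $0<\beta<\alpha$ and $f=(-\Delta)^{\beta/2}g$, where $g$ satisfies \eqref{weight}. Then, with $c=c(n,N,\alpha,\beta)$,
\begin{equation}\label{fg}
[f]_{\alpha,B_r(x)}\le c\,r^{\alpha-\beta}\int_{\R^n}\Big(1+\frac{|x-y|}r\Big)^{-n-\beta}d|g|(y)
\end{equation}
and $\bI_\alpha^f(x,\infty)\le c\,I_{1-\beta}|g|(x)$.
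\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(B_r(x))$ with $[\phi]_{C^{0,\alpha}}\le1$. Then $|\phi|\le r^\alpha$, and since $\beta<\alpha$,
\[
|(-\Delta)^{\beta/2}\phi(y)|\le c\int_{\R^n}\frac{|\phi(y)-\phi(z)|}{|y-z|^{n+\beta}}\,dz\le c\,r^{\alpha-\beta}\Big(1+\frac{|x-y|}r\Big)^{-n-\beta}.
\]
This proves \eqref{fg}. The second claim follows from Fubini's theorem and the identity
\[
\int_0^\infty r^{1-n-\beta}\Big(1+\frac{|x-y|}r\Big)^{-n-\beta}\frac{dr}r=c\,|x-y|^{1-\beta-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $u$ be a weak solution with $Du\in L^p(\R^n)$ and an arbitrary datum $f$. The average in \eqref{local} tends to zero as $R\to\infty$. Hence
\begin{equation}\label{apriori}
|Du|^{p-1}\le c\,\bI_\alpha^f(\cdot,\infty)\quad\text{a.e.}
\end{equation}
Together with Lemma \ref{lem:riesz}, this proves \eqref{global}.

We turn to existence. Let $g_j=(\mathbf 1_{B_j}g)*\varrho_{1/j}\in C_c^\infty(\R^n)$ and $F_j=DI_{2-\beta}g_j$, so that $-\dv F_j=(-\Delta)^{\beta/2}g_j$. The field $F_j$ is smooth, and $|F_j|+|x||DF_j|\le C_j|x|^{1-n-\beta}$ for large $|x|$. Multiplying $F_j$ by a cutoff function at a large enough scale, we obtain $\tilde F_j\in C_c^\infty(\R^n)$ such that
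\[
f_j:=-\dv\tilde F_j=(-\Delta)^{\beta/2}g_j+b_j,\qquad\|b_j\|_{L^1}+\|b_j\|_{L^\infty}\le\frac1j.
\]
Then $f_j\to f$ as distributions. By \eqref{fg}, $\sup_j[f_j]_{\alpha,B}<\infty$ for every ball $B$.

Let $u_j$ minimize $\int_{\R^n}\big(\frac1p|Dv|^p-\tilde F_j:Dv\big)$ among all maps with $Dv\in L^p(\R^n)$. It is a weak solution with datum $f_j$. By \eqref{apriori} and Lemma \ref{lem:riesz},
\[
|Du_j|^{p-1}\le c\,I_{1-\beta}|g_j|+c\,I_1|b_j|\le c\,\varrho_{1/j}*I_{1-\beta}|g|+\frac cj.
\]
By \eqref{weight}, $I_{1-\beta}|g|$ is locally integrable. So Theorem \ref{thm:compact} applies and produces an approximable solution with datum $f$. The last estimate passes to the limit in $L^1_\loc$ and gives \eqref{global}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BB}]
Let $\beta=\alpha/2$ and $g=I_\beta\mu$, so that $\mu=(-\Delta)^{\beta/2}g$. Since $I_{1-\beta}|g|\le I_1|\mu|$ is locally integrable, \eqref{weight} holds.

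We use the following theorem of Stolyarov \cite{St}; for divergence-free fields it is \cite[Theorem 1.1]{HS}. Let $\mathcal W$ be a closed, translation and dilation invariant space of $\R^N$-valued tempered distributions that contains no $\xi\delta_0$ with $\xi\ne0$. Then
\[
\|I_\beta F\|_{L^{n/(n-\beta),1}}\le c\,\|F\|_{L^1}\qquad\text{for all }F\in\mathcal W\cap L^1.
\]
We apply this to $\mathcal W=\ker L(D)$ and $F=\mu*\varrho_\tau$. Letting $\tau\to0$ and using the Fatou property of the Lorentz norm, we get $\|g\|_{L^{n/(n-\beta),1}}\le c\,|\mu|(\R^n)$. By O'Neil's inequality \cite{ON}, $I_{1-\beta}$ maps $L^{n/(n-\beta),1}$ boundedly into $L^{n/(n-1),1}$. Thus
\[
\big\|I_{1-\beta}|g|\big\|_{L^{n/(n-1),1}(\R^n)}\le c\,|\mu|(\R^n).
\]
The first estimate now follows from \eqref{global}. The second follows from \eqref{local} and Lemma \ref{lem:riesz}, since $\|\mathbf 1_{B_R}\|_{L^{n/(n-1),1}}=cR^{n-1}$.
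\end{proof}

\subsection{A restriction on the order}\label{sec:example}

\begin{proof}[Proof of Remark \ref{rem:sharp}]
Let $1<p<2$, $p-1<\alpha\le1$ and $0<\delta<a<1/4$. In $B_2$, consider the Lipschitz function
\[
u(x)=x_1\chi(x_2),\qquad\chi(t)=\min\Big\{1,\Big(1-\frac{|t|-a}\delta\Big)_+\Big\}.
\]
Let $V=A(Du)$ and $f=-\dv V$. In the layers $a<|x_2|<a+\delta$ we have $|x_1|/\delta\le|Du|\le3/\delta$ and $|D^2u|\le2/\delta$. Therefore $|V|\le c\delta^{1-p}$ and $|DV|\le c\delta^{1-p}|x_1|^{p-2}$ there. Outside the layers, $V$ equals the divergence-free field $V_0=(1,0,\dots,0)\,\mathbf 1_{\{|x_2|\le a\}}$. Including the jumps across the faces of the layers, we see that $f$ is a measure and that
\[
|f|(B_2)\le c\,\delta^{1-p},\qquad\|V-V_0\|_{L^1(B_2)}\le c\,\delta^{2-p}.
\]
Let $\phi\in C_c^\infty(B_1)$ with $[\phi]_{C^{0,\alpha}}\le1$, and let $\phi_\delta=\phi*\varrho_\delta$. Then
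\[
|\langle f,\phi\rangle|\le|f|(B_2)\,\|\phi-\phi_\delta\|_\infty+\|V-V_0\|_{L^1(B_2)}\|D\phi_\delta\|_\infty\le c\,\delta^{\alpha+1-p}.
\]
Since $f=0$ in $B_a$, the right-hand side of \eqref{local} with $x=0$ and $R=1$ is at most a constant multiple of
\[
a^{1-n-\alpha}\delta^{\alpha+1-p}+a+\delta^{2-p}.
\]
This tends to zero if we let first $\delta\to0$ and then $a\to0$. On the other hand, $|Du(0)|=1$.
\end{proof}

\end{document}
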